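\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\ds}{d_{\mathrm{spec}}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Power lower bounds for non-vanishing on ${\rm GL}(4)\times{\rm GL}(2)$]{Spectral reciprocity without parity and power lower bounds for non-vanishing on ${\rm GL}(4)\times{\rm GL}(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

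\begin{abstract}
Let $\Pi$ be a self-dual cusp form for ${\rm SL}(4,\Z)$. We show that $L(1/2,\Pi\times\pi)\neq0$ for $\gg T^{2/3-\eps}$ Hecke cusp forms $\pi$ for ${\rm SL}(2,\Z)$, holomorphic or Maa{\ss}, with spectral parameter up to $T$, and that every window $[T,T+T^{1/3+\eps}]$ with $T$ large contains one. For Maa{\ss} forms alone we obtain $T^{3/11-\eps}$, and $T^{1/2-\eps}$ along a sequence of $T$. The previous count, due to Blomer, Li and Miller, was an arbitrarily large multiple of $\log\log T$. We also obtain a power of $T$ without assuming that $\Pi$ is self-dual. The proofs rest on a reciprocity formula that exchanges Maa{\ss} forms with holomorphic forms, a difference equation for its kernel, and an uncertainty principle.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the number of cusp forms $\pi$ of level one for which $L(1/2,\Pi\times\pi)\neq0$, where $\Pi$ is a fixed cusp form on ${\rm GL}(4)$. Blomer, Li and Miller \cite[Theorem 4]{BLM} proved that if $\Pi$ is self-dual and unramified at all finite places, then infinitely many Maa{\ss} forms have this property. They found at least $c\log\log T$ of them with spectral parameter up to $T$, for any fixed $c$ and large $T$. We know of no later improvement for general $\Pi$ in this family. For the companion problem of twists by Dirichlet characters, non-vanishing was established by Radziwi{\l}{\l} and Yang \cite{RY}.

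The usual way to a power of $T$ is to compare a first and a second moment. Here the family has about $T^2$ members, no asymptotic formula for the first moment is available, and the large sieve bounds the second moment only by $T^{4+\eps}$. Even the conjectured first moment would therefore give no growing count. We proceed differently and show that a spectral measure which satisfies a reciprocity law cannot have a very sparse cuspidal part. This gives the count $T^{2/3-\eps}$ (Theorem \ref{short} below) and a power of $T$ in the original family of Maa{\ss} forms (Theorem \ref{maass}). It also allows us to drop self-duality (Theorem \ref{general}).

\subsection{Spectral reciprocity without parity}
Throughout, $\Pi$ is a cuspidal automorphic representation of ${\rm PGL}(4)$ over $\mathbb Q$, unramified at all finite places, and implied constants may depend on it. The letter $\pi$ denotes a Hecke cusp form for ${\rm SL}(2,\Z)$. A Maa{\ss} form has spectral parameter $t_\pi>0$ and parity $\epsilon_\pi$. For a holomorphic form of weight $k$ we put $t_\pi=i(k-1)/2$. Let
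$$L^*(\pi):=\frac{L(1/2,\Pi\times\pi)}{L(1,{\rm Sym}^2\pi)},\qquad E(t):=\frac{L(1/2+it,\Pi)L(1/2-it,\Pi)}{\zeta(1+2it)\zeta(1-2it)},$$
and define, for even $h$,
$$\M^\pm(h):=\sum_{\pi\text{ Maa{\ss}}}\epsilon_\pi^{(1\mp1)/2}L^*(\pi)h(t_\pi)+\frac1{2\pi}\int_\R E(t)h(t)\,dt,\qquad \M^\hol(h):=\sum_{\pi\text{ hol}}L^*(\pi)h(t_\pi).$$
We regard $\M^\pm$ as measures on $[0,\infty)$. A tilde indicates that $\Pi$ is replaced by its contragredient. If $\Pi$ is self-dual, then $L^*(\pi)$ is real and $E\geq0$ on $\R$.

Let $(\mu,\beta)$ be the representation parameter of $\Pi$ as in \cite[\S1.1]{BLM}, so that $\sum\mu_j=0$ and $\sum\beta_j$ is even. Put
$$G_\eta(s):=\frac{\Gamma(s)}{(2\pi)^{s}}\big(e^{i\pi s/2}+(-1)^\eta e^{-i\pi s/2}\big),\qquad \mathcal G_\eta(s):=\prod_{j=1}^4G_{\eta+\beta_j}(s+\mu_j),$$
$$g_\pm(z):=\tfrac12(2\pi)^{-4z}\big(\mathcal G_0(\tfrac12-z)\pm\mathcal G_1(\tfrac12-z)\big),$$
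$$\Gamma_t(z):=\Gamma(z+it)\Gamma(z-it),\qquad j_t^+(z):=\Gamma_t(z)\cos\pi z,\qquad j_t^-(z):=\Gamma_t(z)\cosh\pi t.$$
For signs $\sigma,\tau$ and small $\delta>0$ we define
$$\K^{\sigma\tau}(t,r):=\int_{\Re z=\delta}j_t^\sigma(z)j_r^\tau(z)g_{\sigma\tau}(z)\frac{dz}{\pi i},\qquad \K^{\sigma\tau}h(r):=\int_\R\K^{\sigma\tau}(t,r)h(t)\,\ds t.$$
Here the index of $g$ is the product of the signs, and $\ds t=t\tanh(\pi t)\,dt/2\pi^2$. The variable $r$ is real, except that for $\tau=+$ it may also be $i(k-1)/2$ with $k\geq12$ even.

For $n\geq100$ we call $h$ \emph{admissible (of order $n$)} if it is even, holomorphic and rapidly decaying in $|\Im t|\leq n$, and vanishes to order at least $n$ at the points of $i(\Z+\frac12)$ in this strip.

\begin{theorem}\label{reci}
For admissible $h$ and $\sigma=+$ we have
\begin{equation}\label{formula}
\M^\sigma(h)=\widetilde\M^\hol(\K^{\sigma+}h)+\widetilde\M^+(\K^{\sigma+}h)+\widetilde\M^-(\K^{\sigma-}h),
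\end{equation}
and all terms converge absolutely.
\end{theorem}

For $\sigma=-$ and self-dual $\Pi$, formula \eqref{formula} is \cite[Theorem 1]{BLM}. Its model is the identity of Kuznetsov and Motohashi \cite{Mo} for the fourth moment on ${\rm GL}(2)$; see \cite{BK,HK} for further relatives. It is remarked in \cite[\S1.4]{BLM} that the case $\sigma=+$ meets convergence problems, and that these disappear if sufficiently many moments of $h$ vanish or if a holomorphic average is subtracted. Theorem \ref{reci} needs no moment condition. This matters because we want to take $h\geq0$.

\subsection{A difference equation}
Write $q(y):=\prod_j(y+\frac12-\mu_j)=y^4+2y^3+c_2y^2+\cdots$ and
$$p(t):=\frac{q(it)}{2it(1+2it)},\qquad a(t):=\frac{q(it-1)}{2it(1-2it)},\qquad b(t):=t^2+1-c_2+p(t)+p(-t).$$
Then $a(t)=t^2/4+O(|t|)$ and $b(t)=t^2/2+O(1)$ for large $t$. Let
$$\W_\sigma h(t):=\sigma\big(a(t)h(t+i)+a(-t)h(t-i)\big)+b(t)h(t).$$
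This is a form of the difference operator of Wilson \cite{Wi}, whose non-polynomial eigenfunctions were studied by Groenevelt \cite{Gr}. The reciprocity transforms diagonalize it.

\begin{theorem}\label{wilson}
If $h$ is admissible of order $n>100$, then $\W_\sigma h$ is admissible of order $n-1$, and
$\K^{\sigma\tau}\W_\sigma h(r)=-r^2\,\K^{\sigma\tau}h(r)$ for all $\sigma,\tau$.
\end{theorem}

\subsection{Application: counting non-zero central values}
Let $\N(T)$ be the number of $\pi$ with $|t_\pi|\leq T$ and $L(1/2,\Pi\times\pi)\neq0$. Let $\N_0(T)$ count the Maa{\ss} forms among them, and $\N_1(T)$ those Maa{\ss} forms for which $\epsilon_\pi L(1/2,\Pi\times\pi)<0$. Thus $\N_1\leq\N_0\leq\N$.

\begin{theorem}\label{short}
Let $\Pi$ be self-dual and $\eps>0$. For all sufficiently large $T$ the window $\big||t_\pi|-T\big|\leq T^{1/3+\eps}$ contains a holomorphic form with $L(1/2,\Pi\times\pi)\neq0$ or a Maa{\ss} form with $L(1/2,\Pi\times\pi)<0$. In particular
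$$\N(T)\gg_\eps T^{2/3-\eps}.$$
\end{theorem}

\begin{theorem}\label{maass}
Let $\Pi$ be self-dual and $\eps>0$. For all sufficiently large $T$ we have
$$\N_0(T)\geq T^{3/11-\eps}\qquad\text{and}\qquad \N_1(T)\geq T^{1/4-\eps}.$$
Moreover $\N_1(T)\geq T^{1/2-\eps}$ for an unbounded set of $T$.
\end{theorem}

\begin{theorem}\label{general}
For every $\Pi$, self-dual or not, every $\eps>0$ and all sufficiently large $T$ we have
$\N(T)\geq T^{1/28-\eps}$. Moreover $L(1/2,\Pi\times\pi)\neq0$ for infinitely many holomorphic $\pi$.
\end{theorem}

If $\Pi$ is of orthogonal type, the central values are non-negative by a theorem of Lapid \cite{La}. Theorem \ref{short} then produces holomorphic forms, and $\N_1$ counts odd Maa{\ss} forms.

When $\Pi$ is a Rankin--Selberg lift from ${\rm GL}(2)\times{\rm GL}(2)$, the central values are squares of triple product periods and much more is known. In that case mean value estimates and the Weyl bound of Blomer, Jana and Nelson \cite{BJN} offer another route to the exponent $2/3$. Windows of length $T^{1/3}$ appear there in the work of Bernstein and Reznikov \cite{BR}, and again in \cite{Ad}, where a reciprocity formula for periods is used to prove upper bounds. Our arguments use no period formula.

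\subsection{Heuristics and further remarks}
By Theorem \ref{wilson}, a test function located at $t$ and oscillating like $e^{ixt}$ is sent by $\K^{++}$ to $(k-1)/2\approx t\cosh(x/2)$, and by $\K^{--}$ to $r\approx t\sinh(x/2)$. A positive bump of width $T^{1/3}$ at $T$ has $x\ll T^{-1/3}$, so $\K^{++}$ keeps it in a window of the same width. The holomorphic spectrum has no continuous part, and the positive Eisenstein term must be accounted for by cusp forms in that window. This is Theorem \ref{short}.

To isolate Maa{\ss} forms we return to $\M^-$. We would like to cut holes in the test function of \cite{BLM} at the forms with non-zero central value. The holes create a dual test function, in which we cut holes again, and so on. Each step costs a factor $\N_0(T)T^{-1/2}$, so the process converges if there are fewer than $T^{1/2}$ such forms. This is the mechanism of the uncertainty principle of Donoho and Stark \cite{DS}. The smaller exponents valid for all $T$ reflect our poor upper bounds for the mean of $E$.

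Without self-duality $E$ has no sign. If there were few non-zero central values, Theorem \ref{reci} would force a local Fourier transform of $E$ to live on a few short intervals. We show that the zeta functions in the denominator of $E$ do not permit this.

One expects $\N_0(T)\gg T^2$ for every $\Pi$, and we fall well short of that. Our test functions do not separate the roughly $T$ forms in a unit interval, so exponents above $1$ would seem to need a different input. We also leave open whether $\N_0(T)\to\infty$ when $\Pi$ is not self-dual.

\section{Analytic toolbox}

We write $\br x=1+|x|$, $x_+=\max(x,0)$ and $v=\Im z$.

Let $a_\Pi(n,m,1)$ be the coefficients of $\Pi$. We have $L(s,\Pi\times\pi)=\sum a_\Pi(n,m,1)\lambda_\pi(n)(nm^2)^{-s}$, a similar formula for Eisenstein series, and $\sum_{nm^2\leq x}|a_\Pi(n,m,1)|^2\ll x$; see \cite[\S2]{BLM}. We shall use the standard bounds
\begin{equation}\label{second}
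\sum_{|t_\pi|\leq X}|L^*(\pi)|^2\ll X^{4+\eps},\qquad \int_0^X|E(t)|\,dt\ll X^{2+\eps}.
\end{equation}
Indeed, by the spectral large sieve \cite[Theorem 2]{DI} and \cite{HL}, a block $n\asymp N$, $m\asymp M$ with $NM^2\leq X^{4+\eps}$ in the approximate functional equation contributes $O(X^\eps M(X^2+N))$ to the first sum. The second bound follows likewise from the mean value theorem for Dirichlet polynomials. By Cauchy--Schwarz and Weyl's law,
\begin{equation}\label{mass}
\text{the total variation of $\M^\pm$ and $\M^\hol$ on $|t|\leq X$ is $O(X^{3+\eps})$.}
\end{equation}

The archimedean $\gamma$-factor of $\Pi\times\pi$ at $1/2$ is a product of four factors of degree two. By Stirling's formula they equal $\pm(|t_\pi|/2\pi)^{2\mu_j}(1+O(|t_\pi|^{-2}))$, with sign $(-1)^{\beta_j}\epsilon_\pi$ for Maa{\ss} forms and $i^k$ for holomorphic forms. The same holds for Eisenstein series. The functional equation therefore gives
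\begin{equation}\label{almost}
\widetilde L^*(\pi)-L^*(\pi)\ll\br{t_\pi}^{-2}|L^*(\pi)|,\qquad \widetilde E(t)-E(t)\ll\br t^{-2}|E(t)|.
\end{equation}
For bounded parameters this is trivial, since the tilde is complex conjugation.

By \cite[\S2]{BLM} we may fix $0<\delta<1/10$ such that $g_\pm$ is holomorphic in $\Re z\leq2\delta$. We are free to decrease $\delta$. Multiplying out the definition gives, with constants $c_0,c_{\pm1}$,
\begin{equation}\label{gexp}
g_+(z)=\frac{c_0-\cos2\pi z}{2\pi^2}\prod_j\Gamma(\tfrac12-z+\mu_j),\quad g_-(z)=(c_1e^{i\pi z}+c_{-1}e^{-i\pi z})\prod_j\Gamma(\tfrac12-z+\mu_j).
\end{equation}
Hence, in vertical strips and for large $|v|$ in the last two relations,
\begin{equation}\label{grec}
g_\pm(z-1)=\pm q(z-1)g_\pm(z),\qquad |g_+(z)|\asymp|v|^{-4\Re z},\qquad g_-(z)\ll|v|^{-4\Re z}e^{-\pi|v|}.
\end{equation}
For real $r$ and $z$ away from poles, Stirling's formula gives
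\begin{equation}\label{jbound}
j_r^\pm(z)\ll\big(\br{v+r}\br{v-r}\big)^{\Re z-1/2}e^{-\pi(\pm|r|\mp|v|)_+}.
\end{equation}
For $\kappa=(k-1)/2$ we have $j^+_{i\kappa}(z)=\pi i^k\Gamma(z+\kappa)/\Gamma(1-z+\kappa)$, and \eqref{jbound} holds without the exponential. In all cases
\begin{equation}\label{jline}
j_r^\pm(\delta+iv)\ll\br{v+r}^{2\delta-1}+\br{v-r}^{2\delta-1},\qquad\text{and so}\qquad \K^{\sigma\tau}(t,r)\ll1.
\end{equation}

Put
$$\T^\tau F(r):=\int_{\Re z=\delta}j_r^\tau(z)F(z)\frac{dz}{\pi i},\qquad \Phi_h^\sigma(z):=\int_\R j_t^\sigma(z)h(t)\,\ds t\quad(\Re z>0),$$
so that $\K^{\sigma\tau}h=\T^\tau(g_{\sigma\tau}\Phi_h^\sigma)$. For admissible $h$, the function $\Phi_h^-$ is holomorphic and $O(\br z^{-40})$ in $|\Re z|\leq20$ by \cite[Lemma 2]{BLM}. Since $j_r^\tau(z+1)=-\tau(z^2+r^2)j_r^\tau(z)$, a contour shift shows
\begin{equation}\label{D}
r^2\,\T^\tau F(r)=\T^\tau D_\tau F(r),\qquad D_\tau F(z):=-\tau F(z-1)-z^2F(z),
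\end{equation}
whenever $F$ is holomorphic and $O(\br z^{-4})$ in $\delta-1\leq\Re z\leq\delta$.

Let $\Sigma$ consist of $i(\Z+\frac12)$ and all $t$ with $\pm it\in\frac12+\mu_j+\Z$ for some $j$. Given $n$, Hermite interpolation provides a real polynomial $Q_0$ such that
$$Q(t):=\big(1-Q_0(t^2)e^{-t^2}\big)^2$$
vanishes to order at least $n+4$ at the finitely many points of $\Sigma$ with $|\Im t|\leq n$. We have $Q\geq0$ on $\R$, and $Q(t)=1+O(e^{-|t|})$ in horizontal strips. This factor will make our test functions admissible. In the applications $n$ is a large constant which is chosen last. A quantity is \emph{negligible} if it is bounded by any prescribed negative power of the large parameter once $n$ is large enough.

Finally we need a soft short interval version of \cite[Lemma 5]{BLM}. Like that lemma, it follows the method of \cite{RS}.

\begin{lemma}\label{eis}
If $\Pi$ is self-dual, then $H^{-1}\int_\R E(t)e^{-(t-T)^2/H^2}dt\to\infty$ as $H\to\infty$, uniformly in $T\in\R$.
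\end{lemma}

\begin{proof}
Let $F(s)=L(s,\Pi)/\zeta(2s)=\sum d(m)m^{-s}$, so that $E(t)=|F(\frac12+it)|^2$. Let $w(t)=(\sqrt\pi H)^{-1}e^{-(t-T)^2/H^2}$. Moving the line of integration to $\Re s=2$, we find for fixed $l$ that
$$\int_\R F(\tfrac12+it)l^{it}w(t)\,dt=\sum_m\frac{d(m)}{\sqrt m}\Big(\frac lm\Big)^{iT}e^{-H^2\log^2(l/m)/4}=\frac{d(l)}{\sqrt l}+o(1).$$
Hence, for fixed $P$,
$$0\leq\int_\R\Big|F(\tfrac12+it)-\sum_{l\leq P}\frac{d(l)}{l^{1/2+it}}\Big|^2w(t)\,dt=\int_\R E(t)w(t)\,dt-\sum_{l\leq P}\frac{|d(l)|^2}l+o(1).$$
The last sum is unbounded in $P$, because on primes $d(p)=a_\Pi(p,1,1)$, and $\sum_{p\leq x}|d(p)|^2\sim x/\log x$ by the proof of \cite[Lemma 1]{BLM}.
\end{proof}

\section{Spectral reciprocity and proof of Theorems \ref{reci} and \ref{wilson}}

Write $\Sp^+=\M^++\M^\hol$, $\Sp^-=\M^-$ and $\check\Phi(z)=\Phi(-z)$. The first lemma is the argument of \cite[\S4]{BLM}, started from the Kloosterman side.

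\begin{lemma}\label{basic}
If $\Phi$ is holomorphic and rapidly decaying in $|\Re z|\leq20$, then
$$\Sp^+(\T^+\check\Phi)=\sum_\pm\widetilde\Sp^\pm\big(\T^\pm(g_\pm\Phi)\big).$$
\end{lemma}

\begin{proof}
Let $3/4<\Re s<1$, and let $\Sp_s^\pm$ be defined like $\Sp^\pm$ with the central point replaced by $1/2+s$. The series
$$\mathcal V^\pm(z):=(2\pi)^{-2z}\sum_{n,m,c\geq1}\frac{a_\Pi(n,m,1)}{(nm^2)^{1/2+s}}\frac{S(\pm n,1,c)}c\Big(\frac n{c^2}\Big)^{-z}$$
converges absolutely for $1/2-\Re s<\Re z<-1/4$. By \cite[Theorem 2 and \S3]{BLM} it continues holomorphically, with polynomial growth, to $1/4-2\Re s<\Re z<-1/4$, and there
\begin{equation}\label{vor}
\mathcal V^+(z)=\sum_\pm g_\pm(z+s)\widetilde{\mathcal V}^\pm(-z-2s).
\end{equation}

Let $\Psi$ be holomorphic and rapidly decaying in $-3/4\leq\Re z\leq10$. Then $\psi(x)=\int\Psi(z)(x/2)^{-2z}dz/\pi i$ satisfies $x^l\psi^{(l)}(x)\ll\min(x^{3/2},x^{-2})$. So the Kuznetsov formula, in the normalization of \cite[\S2]{BLM}, applies to $\sum_cS(\pm n,1,c)c^{-1}\psi(4\pi\sqrt n/c)$. Its kernels have Mellin transforms $2^uj_r^\pm(u/2)$ by \cite[Appendix]{BLM}. By Parseval the spectral weight is $\T^\pm\check\Psi(r)$, which is $O(\br r^{-10})$ by \eqref{D}. Summing over $n$ and $m$, we get
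\begin{equation}\label{kuz}
\int\Psi(z)\mathcal V^\pm(z)\frac{dz}{\pi i}=\Sp_s^\pm(\T^\pm\check\Psi)
\end{equation}
on any line in the strip of holomorphy.

Apply \eqref{kuz} to $\Phi$, insert \eqref{vor}, and apply \eqref{kuz} for $\widetilde\Pi$ to $\Psi(z)=\Phi(-z-2s)g_\pm(-z-s)$. The result is
$$\Sp_s^+(\T^+\check\Phi)=\sum_\pm\widetilde\Sp_s^\pm\big(\T^\pm[\Phi(z-2s)g_\pm(z-s)]\big).$$
The weights are holomorphic in $-\delta<\Re s<1$ and locally uniformly $O(\br r^{-10})$ by \eqref{D}. By the convexity bound the identity continues to $s=0$.
\end{proof}

We want to take $\Phi=\Phi_h^+$, which does not decay rapidly. To describe it, let $\Delta\alpha(z)=\alpha(z-1)-\alpha(z)$. We say that $\alpha$ has \emph{degree $-m$} if $\Delta^l\alpha(z)\ll|z|^{-m-l}$ for $0\leq l\leq3$, $|\Re z|\leq5$ and large $|v|$. Degrees add under multiplication.

\begin{lemma}\label{symbol}
Let $h$ be admissible and $m(h)=\int h\,\ds t$. Then $\Phi_h^+$ is holomorphic and of polynomial growth in $|\Re z|\leq20$. If we define $\varphi_h$ and $\rho$ by
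$$\Phi_h^+(z)=j_0^+(z)\varphi_h(z),\qquad g_+(z)j_0^+(z)=j_0^+(-z)\rho(z),$$
then $\varphi_h-m(h)$ and $\rho-1$ have degree $-1$.
\end{lemma}

\begin{proof}
The reflection formula gives
$$\frac{\Gamma(z+it)}{\Gamma(1-z+it)\cosh\pi t}=\frac{j_t^+(z)}\pi(\tan\pi z-i\tanh\pi t).$$
As $h$ is even, it follows that
$$\Phi_h^+(z)=\frac i{2\pi}\int\frac{\Gamma(z+it)}{\Gamma(1-z+it)}\frac{h(t)t}{\cosh\pi t}\,dt.$$
The zeros of $h$ allow us to move the contour to $\Im t=-30$, which gives the continuation. The range $|t|>|z|^{1/2}$ contributes less than any power of $|z|$. In the remaining range $j_t^+(z)/j_0^+(z)=1+O(\br t^2/|z|)$. Thus $\varphi_h(z)=m(h)+O(1/|z|)$. The bounds for the differences follow inductively from $\varphi_h(z+1)-\varphi_h(z)=z^{-2}\varphi_{t^2h}(z)$.

By \eqref{gexp} and $\sum\mu_j=0$,
$$\rho(z)=\frac{(c_0-\cos2\pi z)\sin^2\pi z}{2\prod_j\cos\pi(z-\mu_j)}\cdot\frac{\Gamma(z)^2\Gamma(z+1)^2}{\prod_j\Gamma(z+\frac12-\mu_j)}=1+O(1/|z|).$$
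The differences are controlled by the rational function $\rho(z-1)/\rho(z)=q(z-1)/(z^2(z-1)^2)=1+O(|z|^{-2})$.
\end{proof}

\begin{lemma}\label{uniform}
Let $F(z)=j_0^+(-z)\alpha(z)$ be holomorphic in $-5\leq\Re z\leq\delta$, where $\alpha$ has degree $-m$ and $m\in\{0,1\}$. Then $\T^+(Fe^{z^2/U^2})(r)\ll\br r^{-2-2m}$, uniformly for $U=1,2,4,\dots$.
\end{lemma}

\begin{proof}
For $U=1$ this follows from \eqref{D}. It remains to sum the contributions of $w_V(z)=e^{z^2/V^2}-e^{4z^2/V^2}$ over $V=2,4,\dots,U$. We have $\Delta^lw_V(z)\ll\br z^{-l}\min(\br z/V,V/\br z)^2$, and $D_+$ acts on functions of the shape $j_0^+(-z)\alpha(z)$ by $\alpha\mapsto z^2\Delta\alpha$. Hence, on $\Re z=\delta$ and for $l\leq3$,
$$D_+^l(Fw_V)(z)\ll\br z^{l-m-1-2\delta}\min(\br z/V,V/\br z)^2.$$
By \eqref{jline} we have $\int_{|v|\leq Y}|j_r^+(\delta+iv)|\,dv\ll Y^{2\delta}$ for $Y\geq1$. Using \eqref{D} with $l=m$ and with $l=m+2$, we obtain
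$$\T^+(Fw_V)(r)\ll\min\big(|r|^{-2m}V^{-1},|r|^{-2m-4}V\big).$$
The sum over $V$ is $O(|r|^{-2m-2})$. For $|r|\leq1$ the lemma is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reci}]
Lemma \ref{basic} with $\Phi=\Phi_h^+e^{z^2/U^2}$ reads
\begin{equation}\label{U}
\Sp^+(f_{1,U})-\widetilde\Sp^+(f_{2,U})=\widetilde\M^-\big(\T^-(g_-\Phi_h^+e^{z^2/U^2})\big),
\end{equation}
where $f_{1,U}$ and $f_{2,U}$ are the transforms of Lemma \ref{uniform} for $\alpha=\varphi_h(-z)$ and $\alpha=\varphi_h(z)\rho(z)$. By Lemma \ref{symbol} these two functions have degree $0$, and their difference has degree $-1$. By Lemma \ref{uniform} and \eqref{almost}, the term of $\pi$ on the left of \eqref{U} is
$$L^*(\pi)(f_{1,U}-f_{2,U})(t_\pi)+\big(L^*(\pi)-\widetilde L^*(\pi)\big)f_{2,U}(t_\pi)\ll|L^*(\pi)|\br{t_\pi}^{-4}$$
uniformly in $U$, and similarly for the Eisenstein term. On the right the weight is uniformly $O(\br r^{-4})$, by \eqref{D} and the exponential decay of $g_-$.

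By \eqref{mass} we may let $U\to\infty$ term by term. The weights $f_{2,U}$ tend to $\K^{++}h$, and those on the right to $\K^{+-}h$. The limit of $f_{1,U}$ is $\T^+\check\Phi_h^+$, the composite of the two Bessel transforms in the Kuznetsov formula. By Sears--Titchmarsh inversion \cite[Appendix B.5]{Iw} it equals $h(r)$ for real $r$ and vanishes at $r=i(k-1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wilson}]
The coefficients of $\W_\sigma$ have at most simple poles, at $0$ and $\pm i/2$. The even function $\W_\sigma h$ cannot have a simple pole at $0$, and the first assertion follows. We have
\begin{equation}\label{contig}
q(z-1)\Gamma_t(z-1)-z^2\Gamma_t(z)=p(t)\Gamma_{t-i}(z)+p(-t)\Gamma_{t+i}(z)-b(t)\Gamma_t(z).
\end{equation}
Indeed, after division by $\Gamma_t(z)$ this is the partial fraction expansion
$$\frac{q(z-1)}{(z-1)^2+t^2}-z^2=p(t)\frac{z+it}{z-1-it}+p(-t)\frac{z-it}{z-1+it}-b(t).$$
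For $\Re z>1$ we integrate \eqref{contig} against $h(t)\cos(\pi z)\,\ds t$ or $h(t)\cosh(\pi t)\,\ds t$, and shift $t$ by $\pm i$ in the first two terms on the right. No poles are crossed, thanks to the zeros of $h$. Since $(t+i)p(t+i)=-ta(t)$, we find
$$-\sigma q(z-1)\Phi_h^\sigma(z-1)-z^2\Phi_h^\sigma(z)=-\Phi^\sigma_{\W_\sigma h}(z).$$
By \eqref{grec} and analytic continuation, $F=g_{\sigma\tau}\Phi_h^\sigma$ satisfies $D_\tau F=-g_{\sigma\tau}\Phi^\sigma_{\W_\sigma h}$. Now \eqref{D} gives the result, except when $\sigma=\tau=+$, where $F$ does not decay.

In that case we carry out the contour shift behind \eqref{D} on the segment $|v|\leq Y$. By Lemma \ref{symbol} and $j_0^+(z)j_0^+(-z)=\pi^2z^{-2}\cot^2\pi z$, the integrand $j_r^+(z+1)F(z)$ tends to the same limit $\pi^2m(h)$ as $v\to\infty$ and as $v\to-\infty$. So the two horizontal segments cancel as $Y\to\infty$, and \eqref{D} remains true.
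\end{proof}

For later use we note that the maximum principle on the circle $|t|=5/4$ gives
\begin{equation}\label{origin}
\sup_{|t|\leq1}|\W_\sigma^mh(t)|\ll_m\sup_{|t|\leq m+2}|h(t)|\qquad(m\leq n-100).
\end{equation}

\section{Short intervals and proof of Theorem \ref{short}}

Let $H=T^{1/3}$ and
$$h(t)=Q(t)\big(e^{-(t-T)^2/H^2}+e^{-(t+T)^2/H^2}\big).$$
This function is admissible of order $n$ and non-negative on $\R$. In the part $\Re t\geq1$ of any horizontal strip, $f=h$ satisfies
\begin{equation}\label{bump}
f^{(l)}(t)\ll_{l,A}H^{-l}\br{(t-T)/H}^{-A}\qquad\text{for all }l,A\geq0.
\end{equation}
With rational functions $e_l(t)=O(|t|)$ we have
$$(\W_+-T^2)f=\frac{t^2}4\big(f(t+i)-2f(t)+f(t-i)\big)+(t^2-T^2)f(t)+\sum_{|l|\leq1}e_l(t)f(t+il).$$
Since $T^2/H^2=TH=T^{4/3}$, the operator $T^{-4/3}(\W_+-T^2)$ preserves \eqref{bump}. The range $|t|\leq1$ is harmless by \eqref{origin}. Applying Theorem \ref{wilson} $m=n-100$ times and then \eqref{jline}, we obtain
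$$\K^{+\tau}h(r)\ll T^{4/3}\Big(\frac{T^{4/3}}{|r^2+T^2|}\Big)^m.$$
By \eqref{mass}, all of the right side of \eqref{formula} is negligible except for the holomorphic forms with $\big||t_\pi|-T\big|\leq T^{1/3+\eps}$.

If their central values all vanish, then $\M^+(h)=o(1)$. If no Maa{\ss} form in the window has a negative central value, then $\M^+(h)\geq\frac1{2\pi}\int Eh-o(1)\gg H$ by Lemma \ref{eis}. For large $T$ these cannot both happen. \qed

\section{Interlude: the kernel for Maa{\ss} forms}

In this section and the next $\Pi$ is self-dual, and we abbreviate $K=\K^{--}$. This kernel is symmetric, and even in each variable.

\begin{lemma}\label{kernel}
{\rm(a)} For real $t,r$ we have
$$\br r^{1/2}\br t\,K(t,r)\ll(\br t\br r)^\eps\min\big(1,\br t/\br r\big)^{1/2}.$$
{\rm(b)} For real $t$ the function $Q(r)K(t,r)$ is holomorphic in $|\Im r|\leq n$. With $C$ independent of $n$, it satisfies there
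$$Q(r)K(t,r)\ll_n(\br t\br r)^C\big(1+\br t/\br r\big)^{2|\Im r|}.$$
\end{lemma}

\begin{proof}
(a) By symmetry it suffices to show $K(t,r)\ll\br t^{5\delta-1}\br r^{-1/2}$ for $0\leq r\leq t$. For bounded $r$ this is clear from \eqref{grec} and \eqref{jbound}, so let $r$ be large. Let $z=x+iv$ with $x\in\{\delta,1/2\}$ and $c\leq|v|\leq r-1$, where $c$ is a large constant, and put $V=\min(|v|,r-|v|)$. By Stirling's formula the integrand is a bounded constant times $\alpha(v)e^{i\phi(v)}(1+O(1/V))$, where
$$\alpha(v)=\big((t^2-v^2)(r^2-v^2)\big)^{x-1/2}|v|^{-4x},\qquad \phi'(v)=\log\frac{(t^2-v^2)(r^2-v^2)}{v^4}.$$
We have $|\phi''|\gg1/V$ and $\alpha'\ll\alpha/V$. By the second derivative test \cite[Lemma 4.4]{Ti} and partial integration, each dyadic range of $V$ contributes $O(V^{1/2}\max\alpha)$.

If $t\geq2r$, we take $x=\delta$. Each dyadic range then gives $O(t^{4\delta-1}r^{-1/2})$, and so do the ranges $|v|\leq c$ and $|v|\geq r-1$ by \eqref{jbound}. If $t<2r$, we treat $|v|\leq r/2$ in the same way and move the rest of the contour to $x=1/2$, where $\alpha\ll r^{-2}$. The horizontal segments and the range $|v|\geq r-1$ give $O(r^{4\delta-2})$, and the dyadic ranges on the new line give $O(r^{-3/2})$.

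(b) For $\Im r\geq0$ the continuation is
$$K(t,r)=\int_{\Re z=\delta}j_t^-j_r^-g_+\frac{dz}{\pi i}+2\cosh\pi r\sum_{0\leq m<\Im r-\delta}\frac{(-1)^m}{m!}\Gamma(-2ir-m)\,(j_t^-g_+)(-ir-m),$$
where we use $\delta/2$ in place of $\delta$ if a pole is close to the contour. The only poles come from $g_+$. They lie in $\Sigma$ and have order at most $4$. This formula gives the bound when $|\Im r|\leq1$. It also gives the bound when $\Re r$ is bounded, if we use the maximum principle near $\Sigma$.

For large $|\Re r|$ we choose a contour with the poles of $\Gamma_t(z)\Gamma_r(z-1)$ on its left and those of $g_+$ on its right. We write $t^2\Gamma_t(z)=\Gamma_t(z+1)-z^2\Gamma_t(z)$, shift $z$ by $1$ in the first term, and apply \eqref{grec} and then \eqref{contig} in the variable $r$. This gives
$$(t^2+b(r))K(t,r)=-p(r)K(t,r-i)-p(-r)K(t,r+i).$$
As $|p(\pm r)|\asymp|r|^2$, each step $r\mapsto r+i$ costs a factor $O(1+t^2/|r|^2)$.
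\end{proof}

For measurable $S\subset[0,\infty)$ we use the entire cut-off function
$$\chi_S(t):=\frac1{\sqrt\pi}\int_S\big(e^{-(t-u)^2}+e^{-(t+u)^2}\big)\,du.$$
We have $\chi_{[0,\infty)}=1$. In horizontal strips $\chi_S(t)\ll e^{-d^2}$, where $d$ is the distance from $|\Re t|$ to $S$. We also need the test function
$$h_T(t):=e^{-t^2/T^2}T^{-4n}\prod_{l=1}^n\big(t^2+(l-\tfrac12)^2\big)^2,$$
for which \cite[Theorem 3]{BLM} states that
\begin{equation}\label{BLMbound}
\M^-(h_T)\ll T.
\end{equation}

\begin{lemma}\label{local}
Let $n\geq200$, $X\leq T^2$ and $S\subset[T^\eps,X]$. Let $f$ be one of the following:
\begin{itemize}
\item $Ku$, where $u(t)\ll T^ce^{-|t|/X}$ on $\R$ and $c\geq0$;
\item $K(t_0,\cdot)$, where $t_0\in[-X,X]$;
\item $h_T$.
\end{itemize}
In the last two cases put $c=0$. Then $h=Q\chi_Sf$ is admissible. With $C$ independent of $n$, we have on the real line
\begin{equation}\label{loc}
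h(t)\ll T^{c+C}e^{-|t|/X},\qquad Kh(r)\ll T^{c+C}(X/|r|)^n\quad(|r|\geq X).
\end{equation}
Moreover
\begin{equation}\label{step}
\M^-(h)=\M^-(Kh)+O\Big(1+T^\eps\int_\R|h(t)|\,dt\Big).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{kernel}(b), $h$ is admissible of order $n$, and
$$h(t)\ll T^{c+C}(1+X/\br t)^{2|\Im t|}e^{-|t|/X}\qquad(|\Im t|\leq n).$$
For real $|t|\geq1$, the value $\W_-^mh(t)$ is a combination of the $h(t+il)$, $|l|\leq m$, with coefficients $O(|t|^{2m})$. Together with \eqref{origin} this gives $\W_-^mh(t)\ll T^{c+C}(\br t+X)^{2m}e^{-|t|/X}$. Theorem \ref{wilson} with $m=n-100$ and \eqref{jline} now yield \eqref{loc}, after enlarging $C$.

By \eqref{formula} with $\sigma=-$, the error in \eqref{step} is $\Sp^+(\T^+(g_-\Phi_h^-))$. By \eqref{mass}, \eqref{grec} and two applications of \eqref{D}, this is
$$\ll\sum_{l=0}^2\int_\R e^{-3|v|}|\Phi_h^-(\delta-l+iv)|\,dv.$$
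On these lines $\Phi_h^-(z)$ equals its defining integral plus the residues at $t=\pm i(z+m)$, $0\leq m<l$. The integral is $\ll\br v^{O(1)}\int|h(t)|\br t^{2\delta}dt$ by \eqref{jbound}, which is acceptable for $\delta\leq\eps/4$. The residues are constant multiples of $\Gamma(2z+m)(z+m)\sin(\pi z)h(i(z+m))$. They contribute $O(1)$, because $\chi_S$ is exponentially small for $|v|\leq T^\eps/2$.
\end{proof}

\section{An uncertainty principle and proof of Theorem \ref{maass}}

Fix $\lambda\in\{0,1\}$, and let $\mathcal A$ be the set of Maa{\ss} forms counted by $\N_\lambda$. Put
$$S:=\bigcup_{\pi\in\mathcal A}[t_\pi-\log t_\pi,t_\pi+\log t_\pi],\qquad \nu:=(1-\chi_S)|\M^-|,\qquad Z(R):=R^{-1/2}\nu([R,2R]).$$
All negative mass of $\M^-$ comes from $\mathcal A$, and there $1-\chi_S(t_\pi)\ll e^{-\log^2t_\pi}$. Hence $\nu$ and $(1-\chi_S)\M^-$ differ by a finite measure.

We have $Z(R)\ll R^3$ by \eqref{mass}. More precisely, for $R\geq2$ and $\eta>0$,
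\begin{equation}\label{apriori}
Z(R)\ll\big(1+\N_\lambda(R^{1+\eta})\big)^{\lambda/2}R^{3/2+\eta}.
\end{equation}
For $\lambda=0$ this is the second bound in \eqref{second}. For $\lambda=1$ we use $|\M^-|(h_R)\leq\M^-(h_R)+2\sum_{\mathcal A}|L^*(\pi)|h_R(t_\pi)$, together with \eqref{BLMbound}, Cauchy--Schwarz and the first bound in \eqref{second}.

\begin{lemma}\label{key}
Fix $0<\eta<1/100$. Suppose that $N\geq1$ and $\N_\lambda(T^{1+\eta})\leq N\leq T^{1/2-\eta}$. Then
\begin{equation}\label{upper}
Z(T)\ll T^{1/2}+NT^{-1/2+\eta}\sup_{T^{1-\eta}/N\leq R\leq T}Z(R).
\end{equation}
On the other hand $Z(T)/T^{1/2}\to\infty$ as $T\to\infty$ through such values.
\end{lemma}

\begin{proof}
The points $t_0\in[T,2T]$ at distance at least $T^{1/3}$ from $S\cup\{T,2T\}$ form a set of measure at least $T/2$. We apply Lemma \ref{eis} at $t_0$ with $H=T^{1/4}$ and integrate over $t_0$. This proves the last assertion.

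For \eqref{upper} put $\xi=\eta/4$. In Steps 1--4 we use only the weaker hypothesis $\N_\lambda(T^{1+\xi})\leq N\leq T^{1/2-\xi}$. Let $\eps$ be small in terms of $\xi$, and let
$$J=\lceil5/\xi\rceil,\qquad \theta=NT^{-1/2}\leq T^{-\xi},\qquad R_0=T^{1-2\xi}/N,\qquad X=T^{1-(J+2)\eps}.$$
The symbol $\lesssim$ hides negligible terms and factors $T^{O_\xi(\eps)}$.

\emph{Step 1: cutting holes.} For $1\leq j\leq J$ define
$$S_j=(S\cup[0,R_0])\cap[T^\eps,T^{1+j\eps}],\qquad P_j=Q\chi_{S_j},\qquad f_0=h_T,\qquad f_j=K(P_jf_{j-1}).$$
By induction, Lemma \ref{local} applies to each $P_jf_{j-1}$. In particular $\br r^4f_j(r)$ is negligible for $|r|\geq\frac12T^{1+(j+1)\eps}$.

\emph{Step 2: small parameters do not interact.} Write $P_{j+1}=P'+P''$ by cutting $S_{j+1}$ into its parts below and above $X$. We claim that $K(P'f_j)(r)$ is negligible for $|r|\leq X$. It equals $\int u_0f_j\,\ds t$ with $u_0=P'K(r,\cdot)$. If $j\geq1$, the symmetry of $K$ turns this into $\int P_j(Ku_0)f_{j-1}\,\ds t$. By \eqref{loc} we may replace $S_j$ by $S_j\cap[0,XT^\eps]$ with negligible error. We arrive at $\int u_1f_{j-1}\,\ds t$, where $u_1$ is as in Lemma \ref{local} with $XT^\eps$ in place of $X$. After $j$ such moves we reach $\int u_jh_T\,\ds t$ with $u_j(t)\ll T^{(j+1)C}\exp(-|t|/T^{1-2\eps})$. This is negligible since $h_T(t)\ll(\br t/T)^{4n}$.

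\emph{Step 3: contraction.} Put
$$x_j=\sup_{|r|\leq X}\br r^{1/2}|f_j(r)|,\qquad y_j=\sup_{|r|\geq X/2}\br r^{1/2}|f_j(r)|.$$
Then $x_0$ is negligible and $y_0\ll T^{1/2}$. The set $S\cap S_{j+1}$ has measure $\lesssim N$, so
$$\int|P''f_j|\,dt\lesssim\theta y_j,\qquad \int|P'f_j|\br t^{1/2}dt\lesssim(R_0+N)x_j+Ny_j.$$
Lemma \ref{kernel}(a) and Step 2 give
$$x_{j+1}\lesssim\theta y_j,\qquad y_{j+1}\lesssim\theta y_j+T^{-2\xi}\theta^{-1}x_j.$$
By induction,
\begin{equation}\label{xy}
x_j\lesssim NT^{-(j-1)\xi},\qquad y_j\lesssim T^{1/2-j\xi}\qquad(1\leq j\leq J).
\end{equation}
It follows that $\int|P_{j+1}f_j|\,dt\lesssim X^{1/2}x_j+\theta y_j\lesssim T^{1-\xi}$ for $0\leq j<J$. By \eqref{mass} it also follows that $\M^-(f_J)\ll1$.

\emph{Step 4: summation.} By \eqref{step} we have $\M^-(f_j)=\M^-((1-P_{j+1})f_j)+\M^-(f_{j+1})+O(T)$. Summing over $j$ and using \eqref{BLMbound}, we get
$$\sum_{j=0}^{J-1}\M^-\big((1-P_{j+1})f_j\big)\ll T.$$
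The term $j=0$ is $\nu(h_T)+O(1)$, and $\nu(h_T)\gg T^{1/2}Z(T)$. For $j\geq1$ only $t\leq\frac12T^{1+(j+1)\eps}$ matters. Up to negligible errors, $|1-P_{j+1}(t)|$ is $O(1)$ for $t\leq2T^\eps$, zero on $[2T^\eps,R_0/2]$, and at most $1-\chi_S(t)$ in the remaining range. Inserting \eqref{xy}, we conclude that
\begin{equation}\label{pre}
Z(T)\ll T^{1/2}+NT^{-1/2+\xi}\sup_{R_0/2\leq R\leq T}Z(R)+T^{-\xi/2}\sup_{T^{1-\eps'}\leq R\leq T^{1+\eps'}}Z(R),
\end{equation}
where $\eps'=(J+2)\eps$ is as small as we please.

\emph{Step 5: removal of the last term.} Let $W$ be the second term on the right of \eqref{upper}. For $m\leq m_0=\lceil16/\xi\rceil$ let $Z_m$ be the supremum of $Z$ on $[T^{1-2m\eps'},T^{1+2m\eps'}]$. If $\eps'$ is small, \eqref{pre} applies at every point of this interval and gives
$$Z_m\ll T^{1/2+m\eps'}+W+T^{-\xi/4}Z_{m+1}\qquad(m<m_0).$$
Here values $R>T$ in the middle term of \eqref{pre} have been absorbed in the last term. Since $Z_{m_0}\ll T^4$, we obtain $Z(T)=Z_0\ll T^{1/2}+W$.
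\end{proof}

\begin{proof}[Proof of Theorem \ref{maass}]
Let $Z^*(T)=\sup_{2\leq R\leq T}Z(R)$. Suppose first that $\N_1(T)\ll T^{1/2-5\eta}$. Then \eqref{upper} with $\lambda=1$ and $N=T^{1/2-2\eta}$ gives $Z(T)\ll T^{1/2}+T^{-\eta}Z^*(T)$ for all large $T$. Hence $Z^*(T)\ll T^{1/2}$, contrary to Lemma \ref{key}. This proves the last assertion.

Now fix $1/5<\alpha<3/(11+\lambda)$ and a small $\eta$. Suppose that $\N_\lambda(T^{1+\eta})\leq N:=T^\alpha$ for some large $T$. Let $R_1=N^2T^{6\eta}$. For $R_1\leq R\leq T$, the bound \eqref{upper} applies at $R$ and gives $Z(R)\ll T^{1/2}+T^{-\eta}Z^*(T)$. By \eqref{apriori} we get
$$Z^*(T)\ll T^{1/2}+Z^*(R_1)\ll T^{O(\eta)}N^{3+\lambda/2}.$$
We have $T^{1-\eta}/N\geq R_1$, so a second application of \eqref{upper} shows
$$Z(R)\ll T^{1/2}+T^{-1/2+O(\eta)}N^{(9+\lambda)/2}\qquad(T^{1-\eta}/N\leq R\leq T).$$
A third application yields
$$Z(T)\ll T^{1/2}+T^{O(\eta)}\big(N+T^{-1}N^{(11+\lambda)/2}\big)\ll T^{1/2}.$$
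By Lemma \ref{key} this is impossible for large $T$. Hence $\N_\lambda(T^{1+\eta})>T^\alpha$ for all large $T$.
\end{proof}

\section{Removing self-duality and proof of Theorem \ref{general}}

Now $\Pi$ is arbitrary. Both parts of Theorem \ref{general} follow from the next lemma.

\begin{lemma}\label{two}
Let $\eps>0$ be small, $R$ sufficiently large, $H=R^{5/6}$ and $t_0\in[R,2R]$. Then the following statements cannot both be true.
\begin{enumerate}
\item The cuspidal part of $\M^+$ has total variation at most $e^{-R}$ on $|t-t_0|\leq HR^\eps$.
\item At most $N:=R^{1/6-4\eps}$ weights $k\leq R^{14/3+3\eps}$ carry a form with $L^*(\pi)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume both. Put
$$w(t)=e^{-(t-t_0)^2/H^2},\qquad \omega(t)=\frac{\Gamma(\frac12-it)}{\Gamma(\frac12+it)},\qquad F(X)=\int E(t)\omega(t)X^{2it}w(t)\,dt.$$
All $t$-integrals in this proof are taken over $R/2\leq\Re t\leq3R$. The errors from this truncation, and from the sides of contour shifts, are negligible because of the factor $w$.

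\emph{Step 1: $F$ has sparse support.} Let $R^{3/2}\leq X\leq\frac12R^{14/3+3\eps}$. The function
$$h(t)=Q(t)\sum_\pm\omega(\pm t)X^{\pm2it}w(\pm t)$$
is admissible, and by (1) the difference $\M^+(h)-F(X)/\pi$ is negligible. Since $\omega(t-i)=-(\frac12+it)^{-2}\omega(t)$, the operator $\W_+-X^2/4$ sends $\omega X^{2it}u$ to $\omega X^{2it}u_1$, where
$$u_1(t)=\frac{X^2}4\big(u(t-i)-u(t)\big)+X^2e_1(t)u(t-i)+b(t)u(t)+X^{-2}e_2(t)u(t+i).$$
Here $e_1=O(1/|t|)$ and $e_2=O(|t|^4)$ are rational functions with poles on the imaginary axis. So $u\mapsto HX^{-2}u_1$ preserves the bounds \eqref{bump} on $|\Re t|\geq1$, with $t_0$ in place of $T$. By Theorem \ref{wilson}, \eqref{origin} and \eqref{jline},
$$\K^{+\tau}h(r)\ll R^2\Big(\frac{X^2}{H|4r^2+X^2|}\Big)^{n-100}.$$
By Theorem \ref{reci} and \eqref{mass}, $F(X)$ is negligible unless $X$ lies in the set $\mathcal B$ where $|\log(X/(k-1))|\leq R^\eps/H$ for one of the weights in (2).

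\emph{Step 2: two recursions.} Let $Y=R^{1/3}$, $B=R^{4/3+\eps}$ and $M(s)=\sum_{d\leq Y}\mu(d)d^{-s}$. We truncate the series for $\zeta(s)$ smoothly at $R^{1+\eps}$. For $0\leq\Re s\leq1$ and $|\Im s|\asymp R$ this gives, up to a negligible error,
$$\zeta(s)M(s)=1+\sum_{Y<l\leq B}c(l)l^{-s},\qquad c(l)\ll R^\eps.$$
Put $X_0=t_0^2/4\pi$, $X_1=1.2X_0$ and $X_2=X_1B^2$.

We first insert $\zeta(1+2it)M(1+2it)$ into the integral $F(X)$. The integrand becomes holomorphic for $\Im t\geq0$. On a line $\Im t=A\geq1$ it is $O_A((R^3Y/X)^{2A})$, by the functional equation of $L(s,\Pi)$. Hence
\begin{equation}\label{back}
F(X)+\sum_{Y<l\leq B}\frac{c(l)}lF(X/l)\quad\text{is negligible for }X_1B\leq X\leq X_2.
\end{equation}

Next we insert $\zeta(-2it)M(-2it)$ instead. By the functional equations of $\zeta(s)$ and $L(s,\Pi)$, the integrand becomes
$$\Omega(t)X^{2it}w(t)\frac{L(\frac12-it,\Pi)L(\frac12-it,\widetilde\Pi)M(-2it)}{\zeta(1-2it)},\qquad \Omega(t):=\frac{\omega(t)\mathcal G_0(\frac12-it)}{G_0(-2it)}.$$
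For $\Im t\geq1$ the fraction is an absolutely convergent series $\sum d(m)m^{it}$ with $d(1)=1$. By Stirling's formula, $|\Omega(t)|\asymp R^{1/2+4\Im t}$. On the real line $\Omega=\alpha e^{i\phi}$, with $\alpha^{(l)}\ll R^{1/2-l}$ and $\phi'(t)=-2\log(t^2/4\pi)$. Put
$$I(X)=\int\Omega(t)X^{2it}w(t)\,dt.$$
Integration by parts shows that $\br{\log(X/X_0)}I(X)$ is negligible outside $[0.9X_0,1.1X_0]$. The second derivative test and Plancherel's theorem give
\begin{equation}\label{I}
I(X)\ll R,\qquad \int_{0.9X_0}^{1.1X_0}|I(X)|^2\frac{dX}X\asymp RH.
\end{equation}
Let $X\geq0.9X_0$. We move the contour far up and expand the series. The terms $m>R$ are negligible there. In the others we move the contour back and obtain $d(m)I(X\sqrt m)$, which is negligible for $m\geq2$. Thus
\begin{equation}\label{forw}
F(X)+\sum_{Y<l\leq B}c(l)F(Xl)-I(X)\quad\text{is negligible for }0.9X_0\leq X\leq X_1B.
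\end{equation}

\emph{Step 3: a maximum principle.} Let $F^*$ be the maximum of $X^{1/2}|F(X)|$ on $[X_1,X_2]$. At a point $X$ where it is attained we use \eqref{forw} if $X\leq X_1B$, and \eqref{back} otherwise. In both cases the points $Xl^{\pm1}$ that occur lie in $[X_1,X_2]$. By Step 1 we have, up to a negligible error,
$$F^*\leq F^*\sum_{\substack{Y<l\leq B\\ Xl^{\pm1}\in\mathcal B}}\frac{|c(l)|}{\sqrt l}\ll F^*NR^\eps\Big(\frac1{\sqrt Y}+\frac{R^\eps\sqrt B}H\Big)\ll F^*R^{-\eps}.$$
So $F^*$ is negligible.

Now \eqref{forw} shows that $I-F$ is negligible on $[0.9X_0,1.1X_0]$. By Step 1, $I$ is negligible there outside $\mathcal B$. Then \eqref{I} gives $RH\ll R^{2+\eps}N/H$, that is, $N\gg R^{2/3-\eps}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Suppose that $\N(R^{14/3+3\eps})\leq R^{1/6-4\eps}$ for a large $R$. Then (2) holds. By the pigeonhole principle some $t_0\in[R,2R]$ has distance more than $HR^\eps$ from all Maa{\ss} forms with $L^*(\pi)\neq0$, so (1) holds as well. Lemma \ref{two} excludes this. Since $\frac16\cdot\frac3{14}=\frac1{28}$, the first assertion follows.

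Suppose now that $L^*(\pi)\neq0$ for only finitely many holomorphic $\pi$. We apply Lemma \ref{basic} to $\widetilde\Pi$ with $\Phi(z)=X^{2z}e^{z^2}$ and let $X\to\infty$. The left side is $O(X^{-2\delta})$ by \eqref{jbound}. On the right we move the contour to $\Re z=-5/2$. The new integral, and the poles with $\Re z=-1$ and $\Re z=-2$, contribute $O(X^{-2})$ in total. The poles at $z=\pm ir$ for real $r$ remain, and we find
$$\sum_\pm\int_0^\infty X^{\pm2ir}e^{-r^2}\Gamma(\pm2ir)\cosh(\pi r)\big(g_+(\pm ir)\,d\M^+(r)+g_-(\pm ir)\,d\M^-(r)\big)\longrightarrow0.$$
As a function of $\log X$ this is the Fourier transform of a finite measure on $\R$. That measure therefore has no atoms, so
$$g_+(ir)\M^+(\{r\})=-g_-(ir)\M^-(\{r\})\qquad(r>0).$$
By \eqref{grec} and \eqref{mass} we get $\M^+(\{r\})\ll e^{-2r}$. Both statements of Lemma \ref{two} then hold with $t_0=R$ for all large $R$, which is impossible.
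\end{proof}

\end{document}
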